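# The noise threshold of large fan-in circuits with noisy wires

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose every gate of a circuit has fan-in at most $k$ and every wire is flipped independently with probability $\delta$. The strong data-processing bound of Evans and Schulman shows that information dissipates if $k(1-2\delta)^2<1$. Majority formulas compute reliably if $k(1-2\delta)^2>\pi/2+o(1)$. We close this gap: the threshold is $\pi/2+o(1)$ for circuits on arbitrary simple directed acyclic graphs, with arbitrary gates and unbounded fan-out. The same bound holds for broadcasting on graphs of subexponential width and for probabilistic cellular automata. We also find the asymptotically optimal error probability at every noise level of this order. In contrast, we show that under state-dependent gate noise, circuits tolerate strictly more noise than formulas.

## 1. Introduction

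### 1.1 The model

Bits take values $\pm1$. Fix $\delta\in(0,1/2)$ and put $\rho=1-2\delta$.

A *circuit* is a finite directed acyclic multigraph whose nodes are inputs and gates. One gate is the output. Each gate has at most $k$ incoming wires and applies an arbitrary, possibly randomized, Boolean function. Size, depth and fan-out are unrestricted, and the graph need not be layered. A *formula* is a circuit in which each gate has at most one outgoing wire.

Under **wire noise**, each wire flips its bit independently with probability $\delta$. Under **gate noise**, each gate's value is flipped independently with probability $\delta$, and all its readers see the same result. We always read the output gate without a final flip. Unless stated otherwise, we consider wire noise.

The *multiplicity* $r\ge1$ of a circuit is the largest number of parallel wires between two nodes. Simple graphs have $r=1$.

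A circuit computes $\varphi:\{\pm1\}^n\to\{\pm1\}$ with *advantage* $a$ if $\varphi(x)\,\mathbb E[\text{output}\mid x]\ge a$ for all $x$. Let $\mathrm{Adv}(k,\rho,r)$ be the supremum of those $a$ such that every Boolean function is computed with advantage $a$ by some circuit of multiplicity at most $r$. Reliable computation means $\mathrm{Adv}>0$.

### 1.2 Previous results

The threshold problem goes back to von Neumann [1]. For odd $k$ let
$$\kappa_k=k\,2^{1-k}\binom{k-1}{(k-1)/2}\sim\sqrt{2k/\pi}.$$
*Formulas* compute reliably exactly when $\rho\kappa_k>1$. This is due to Hajek and Weller [2] for $k=3$ and to Evans and Schulman [3] for all odd $k$. Evans and Pippenger [4] and Unger [5] settled formulas with $k=2$, and Unger conjectured the same threshold for circuits.

For *circuits*, Feder [6], extending Pippenger [7], proved impossibility when $k\rho<1$. Evans and Schulman [8] improved this to $k\rho^2<1$. Their bound holds under both kinds of noise and, to my knowledge, has remained the best one for arbitrary gates.

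Polyanskiy and Wu extended it to Bayesian networks [9] and introduced nonlinear Dobrushin curves for circuits with power constraints [10]. A recent extension of the latter is [11].

Makur, Mossel and Polyanskiy [12] studied the storage of one bit under wire noise. They showed that random layered graphs of logarithmic width with majority gates succeed when $\rho\kappa_k>1$. They conjectured that no other gates do better on those graphs, and proved a partial converse for decoders that see a single vertex.

### 1.3 New results

**Theorem 1 (dissipation).** For all $0<\lambda<\theta<1$ there are $\gamma,C>0$ with the following property. Consider a circuit with wire noise such that
$$\tfrac2\pi k\rho^2\le\lambda^2,\qquad r\le\gamma k .$$
Its executions $X,X'$ on any two inputs can be coupled so that, for every node $v$,
$$\mathbb P(X_v\ne X_v')\le C\theta^{d(v)}.$$
Here $d(v)$ is the length of a shortest directed path to $v$ from an input node at which the two inputs differ.

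The rate is sharp as $k\to\infty$, since on majority trees the signal decays at rate $\rho\kappa_k$.

**Corollary 2 (threshold).** For circuits without parallel wires, or more generally of multiplicity $o(k)$, the supremum of the wire noise levels that permit reliable computation is
$$\delta_c(k)=\frac12-(1+o(1))\sqrt{\frac{\pi}{8k}}.$$

**Corollary 3 (memory).** Let $\varepsilon>0$, $k\ge k_0(\varepsilon)$ and $k\rho^2\le\pi/2-\varepsilon$. In (a) and (b), layer $0$ holds one source bit and layer $n$ has $L_n$ gates that read layer $n-1$. Let $\Delta_n$ be the total variation distance between the laws of layer $n$ under the two source values.

- **(a)** If the graph is simple and $\log L_n=o(n)$, then $\Delta_n\to0$ for every choice of gates.
- **(b)** If $L_n=\Theta(\log n)$ and each gate chooses $k$ parents independently and uniformly, then almost surely $\Delta_n\to0$ for every choice of gates. The gates may depend on the graph.
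- **(c)** Consider a probabilistic cellular automaton on a countable set of sites. If each site applies an arbitrary function to at most $k$ distinct sites read through noisy wires, the automaton is exponentially ergodic.

Part (b) proves the conjecture of [12] to leading order in $k$.

The next theorem determines the optimal error probability, and it also covers a large class of circuits with gate noise. Call a circuit *layered* if each gate reads only inputs and gates of the preceding layer. Its *congestion* is the largest number of directed paths of length two between two gates. Small congestion allows unbounded fan-out.

**Theorem 4 (optimal reliability).** Let $k\to\infty$, $k\rho^2\to c^2\in(0,\infty)$ and $1\le r=o(k)$. Then $\mathrm{Adv}(k,\rho,r)\to a_*(c)$, the largest solution of
$$a=\operatorname{erf}(ca/\sqrt2).$$
The same limit holds under gate noise for layered circuits of congestion at most $r$. In both cases formulas attain it.

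Note that $a_*(c)>0$ exactly when $c^2>\pi/2$.

Von Neumann also proposed a more general model, which we call **state-dependent noise**. Gates are evaluated in topological order. Each gate other than the output flips with conditional probability *at most* $\delta$. This probability may depend on the input and on all values computed so far, including the gate's own. A circuit must work for every such noise process. Here fan-out does help.

**Theorem 5 (separation).** Under state-dependent noise:

- **(a)** If $k\ge150$ and $k\rho^2\ge50$, circuits compute every Boolean function with error at most $1/24$.
- **(b)** If $\varepsilon>0$, $k\ge k_0(\varepsilon)$ and $k\rho^2\le(1-\varepsilon)\ln k$, no formula has positive advantage on a function that depends on more than $k+k^2$ variables.

### 1.4 Method

Let $F(x)$ be the mean output of a gate whose parents hold $x$. The constant $2/\pi$ comes from a bound on $\nabla F(x)$ at each fixed $x$. Dobrushin's argument would instead need a bound on $\sum_j\sup_x|\partial_jF(x)|$. The supremum inside the sum is a real obstacle, because a gate can use some wires to decide which others to listen to.

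We therefore condition on the whole first execution and measure conditional disagreement probabilities in $L^2$, in the spirit of Marton's transport distance [13]. The gradients of $F$ form a family of low complexity, a notion used by Chatterjee and Dembo [14] for large deviations. This lets us control the error terms uniformly in $x$ by vector-valued martingales.

We use two standard inequalities.

- **Hypercontractivity** [15, Ch. 9]. For $g:\{\pm1\}^d\to\mathbb R$, $\ \sum_S3^{-|S|}\hat g(S)^2\le\|g\|_{4/3}^2$.
- **Berry–Esseen in Wasserstein distance** [16, Ch. 4]. If $S$ is a sum of independent centered variables bounded by $b$, then $\mathbb E|S|\le\sqrt{(2/\pi)\operatorname{Var}S}+Cb$ for an absolute constant $C$.

## 2. One noisy gate

In this section $\rho\le1/2$ and $k\rho^2\le K$, and constants $C$ depend only on $K$. The symbol $|\cdot|$ denotes the Euclidean norm.

A gate with $d\le k$ wires is described by its mean output $f:\{\pm1\}^d\to[-1,1]$. Put
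$$F(x)=\sum_S\hat f(S)\rho^{|S|}x^S\quad(x\in[-1,1]^d),\qquad p=\frac{1-|F(0)|}2 .$$
Thus $F(x)=\mathbb Ef(Y)$, where the $Y_j$ are independent bits with means $\rho x_j$.

**Lemma 6.** There are vectors $h_1,\dots,h_d$ in a Euclidean space, and a map $\phi$ from $[-1,1]^d$ to its unit ball, such that:

1. $\partial_jF(x)=\langle h_j,\phi(x)\rangle$;
2. $\sum_j|h_j|^2\le Cp^{3/2}/k$, and hence $\sum_j|h_j|\le Cp^{3/4}$;
3. $|\phi(x)-\phi(y)|\le C|x-y|/\sqrt k$.

Moreover, $1-|F(x)|\ge p^{4/3}/C$ for all $x$.

*Proof.* Let $\Lambda=(1+6\rho^2)^{d/2}\le e^{3K}$. Index coordinates by $R\subseteq[d]$ and set
$$\phi(x)_R=\Lambda^{-1}(\sqrt6\rho)^{|R|}x^R,\qquad (h_j)_R=\Lambda\rho\,6^{-|R|/2}\hat f(R\cup\{j\})\,\mathbf 1_{j\notin R}.$$
Property 1 is immediate. Also $\langle\phi(x),\phi(y)\rangle=\Lambda^{-2}\prod_j(1+6\rho^2x_jy_j)$, so $|\phi|\le1$.

Differentiating this product gives $|\partial_i\phi|^2\le6\rho^2$ and $|\langle\partial_i\phi,\partial_j\phi\rangle|\le36\rho^4$ for $i\ne j$. The squared operator norm of the Jacobian is thus at most $6\rho^2+36k\rho^4\le C/k$. This proves property 3.

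Choose the sign so that $g=(1\pm f)/2$, which takes values in $[0,1]$, has mean $p$. Since $n6^{1-n}\le3\cdot3^{-n}$, hypercontractivity gives
$$\sum_j|h_j|^2=\Lambda^2\rho^2\sum_S|S|6^{1-|S|}\hat f(S)^2\le12\Lambda^2\rho^2\|g\|_{4/3}^2\le Cp^{3/2}/k.$$

Finally let $g$ be either of $(1\pm f)/2$, and let $\ell(y)=\prod_j(1+\rho x_jy_j)$. Under the uniform measure, $\mathbb E\ell^{-3}\le(1+C\rho^2)^k\le C$. Hölder's inequality gives
$$p\le\mathbb Eg\le(\mathbb Eg\ell)^{3/4}(\mathbb E\ell^{-3})^{1/4}.$$
Since $\mathbb Eg\ell=(1\pm F(x))/2$, the last claim follows. ∎

Write $Hz=\sum_jz_jh_j$. Then
$$|\nabla F(x)\cdot z|\le|Hz|\qquad\text{for all }x,z.\tag{1}$$

**Lemma 7.** Let $\varepsilon>0$ and $k\ge k_0(\varepsilon,K)$. Every gate has weights $w_j\ge0$ with $\sum_jw_j\le\frac2\pi k\rho^2+\varepsilon$ such that
$$\sum_j|\partial_jF(x)|\,|z_j|\le\Big(\sum_jw_jz_j^2\Big)^{1/2}\qquad\text{for all }x\in[-1,1]^d,\ z\in\mathbb R^d.$$

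*Proof.* Fix $\tau\in(0,1)$ and let $J=\{j:|h_j|>\tau/\sqrt k\}$. By Lemma 6, $|J|\le C/\tau^2$.

Fix $x$. Put $g_j=\partial_jF(x)$ for $j\notin J$ and $g_j=0$ for $j\in J$, so that $|g_j|\le\tau/\sqrt k$. Let $Y$ be as above and $\xi_j=Y_j/(1+\rho x_jY_j)$. These variables are independent, centered and bounded by $2$, with variance at most $1/(1-\rho^2)$. Also $\partial_jF(x)=\rho\,\mathbb E[f(Y)\xi_j]$. Hence
$$|g|^2\le\rho\,\mathbb E\Big|\sum_jg_j\xi_j\Big|\le\rho\sqrt{\frac{2}{\pi(1-\rho^2)}}\;|g|+\frac{C\tau}k .$$
The inequality $t^2\le at+b$ implies $t^2\le a^2+2b$. So $|g|^2\le\sigma/k$, where
$$\sigma=\frac{2k\rho^2}{\pi(1-\rho^2)}+C\tau.$$
Apply Cauchy–Schwarz separately to $J$ and its complement:
$$\Big(\sum_j|\partial_jF(x)||z_j|\Big)^2\le\frac{(1+\tau)\sigma}k\sum_jz_j^2+\frac C{\tau k}\sum_{j\in J}z_j^2 .$$
These weights do not depend on $x$, and their sum is at most $(1+\tau)\sigma+C/(\tau^3k)$. Take $\tau$ small and then $k$ large. ∎

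## 3. Proof of Theorem 1

Fix $\lambda_1\in(\lambda,\theta)$ and put $\eta=r/k\le\gamma$. Since $k\ge1/\gamma$, for small $\gamma$ Section 2 applies with $K=2$, and Lemma 7 gives $\sum_jw_j\le\lambda_1^2$. Constants below may depend on $\lambda_1$ and $\theta$, but not on $\gamma$, $k$ or the circuit.

### 3.1 The coupling and a conditional norm

Number the nodes in topological order. For a gate $v$, let $\mu_v$ be its function $F$ evaluated at the bits that its parents send in the execution $X$. For an input node let $\mu_v$ be its value. Define $\mu'_v$ in the same way from $X'$.

Take independent uniform variables $U_v\in(-1,1)$. Set $X_v=1$ exactly when $U_v\le\mu_v$, and $X'_v=1$ exactly when $U_v\le\mu'_v$. Put
$$u_v=X_v'-X_v,\qquad e_v=\mu_v'-\mu_v,\qquad M_v=u_v-e_v .$$
With $\mathcal F_v=\sigma(U_1,\dots,U_v)$ we have
$$\mathbb E[M_v\mid\mathcal F_{v-1}]=0,\qquad\mathbb E\big[|u_v|\mid\mathcal F_{v-1}\big]=|e_v|.\tag{2}$$

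Let $\mathcal G_v=\sigma(X_1,\dots,X_v)$, and write $\overline Z=\mathbb E[Z\mid X]$ for conditioning on the whole first execution. If $Z$ is $\mathcal F_v$-measurable, then $\overline Z=\mathbb E[Z\mid\mathcal G_v]$. This holds because the later values of $X$ are functions of $X_1,\dots,X_v$ and of fresh uniform variables. Consequently, *the map $Z\mapsto\overline Z$ sends $(\mathcal F_v)$-martingale differences to $(\mathcal G_v)$-martingale differences.*

For $Z\ge0$ define $\|Z\|_*=\|\overline Z\|_2$. This functional is monotone and subadditive. We track three quantities:
$$A_v=\big\||e_v|\big\|_*,\qquad B_v=\|e_v^2\|_*,\qquad D_v=\big\||u_v|\big\|_* .$$

By (2), $\overline{|e_v|}=\mathbb E\big[\,\overline{|u_v|}\mid\mathcal G_{v-1}\big]$. Hence $A_v\le D_v$. Also, the variables
$$N_v=\overline{|u_v|}-\overline{|e_v|}$$
are orthogonal, with $\|N_v\|_2\le D_v$. Since $M_v^2\le4|u_v|+4|e_v|$, we have $\|M_v^2\|_*\le8D_v$.

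**Lemma 8.** For deterministic vectors $g_s$ indexed by nodes,
$$\Big\|\,\Big|\sum_sg_sM_s\Big|^2\Big\|_*\le48\sum_s|g_s|^2D_s .$$

*Proof.* Put
$$S_n=\sum_{s\le n}g_sM_s,\quad Z_n=\overline{|S_n|^2},\quad z=\max_n\|Z_n\|_2,\quad\sigma=\sum_s|g_s|^2\|M_s^2\|_*.$$
Expanding the square gives
$$Z_n=\sum_{s\le n}|g_s|^2\,\overline{M_s^2}+2\sum_{s\le n}Q_s,\qquad Q_s=\overline{\langle S_{s-1},g_s\rangle M_s}.$$
The $Q_s$ are martingale differences and hence orthogonal. Conditional Cauchy–Schwarz gives $Q_s^2\le|g_s|^2Z_{s-1}\overline{M_s^2}$. Therefore $\mathbb EQ_s^2\le|g_s|^2z\,\|M_s^2\|_*$.

It follows that $z\le\sigma+2\sqrt{z\sigma}$, so $z\le(1+\sqrt2)^2\sigma\le6\sigma$. ∎

### 3.2 Three inequalities at a gate

Fix a gate $v$ with $d(v)<\infty$, and let $F,h_j,\phi,w_j,p$ be as in Section 2. Let $A,B,D$ be the maxima of $A_s,B_s,D_s$ over its parents $s$.

For a wire $j$ into $v$, write $x_j,u_j,e_j,M_j,N_j$ for the values of $X,u,e,M,N$ at its tail. Write $\mathbf x,\mathbf u,\mathbf e,\mathbf M$ for the corresponding vectors. Then
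$$e_v=F(\mathbf x+\mathbf u)-F(\mathbf x),\qquad\mathbf u=\mathbf e+\mathbf M.$$

If vectors indexed by wires are added up according to their tails, the sum of their squared norms grows by a factor of at most $r$. Lemmas 6 and 8 therefore give
$$\big\|\,|H\mathbf M|^2\big\|_*\le C\eta D.\tag{3}$$

**Step 1: the bound on $B_v$.** We have $e_v=\int_0^1\nabla F(\mathbf x+t\mathbf u)\cdot(\mathbf e+\mathbf M)\,dt$. By Lemma 7 and (1),
$$|e_v|\le\Big(\sum_jw_je_j^2\Big)^{1/2}+|H\mathbf M|.$$
Square this using $(a+b)^2\le a^2/\lambda_1+b^2/(1-\lambda_1)$, and apply (3):
$$B_v\le\lambda_1B+C\eta D.\tag{4}$$

**Step 2: the bound on $A_v$.** Fix $\varepsilon\in(0,1)$. Write $e_v=\nabla F(\mathbf x)\cdot\mathbf u+R$. By Lemma 6,
$$|R|=\Big|\int_0^1\langle H\mathbf u,\phi(\mathbf x+t\mathbf u)-\phi(\mathbf x)\rangle\,dt\Big|\le\frac{C|H\mathbf u||\mathbf u|}{\sqrt k}\le\frac{\varepsilon|\mathbf u|^2}k+\frac C\varepsilon|H\mathbf u|^2 .$$
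Here $|\mathbf u|^2=2\sum_j|u_j|$ and $|H\mathbf u|^2\le(C/k)\sum_je_j^2+2|H\mathbf M|^2$. So
$$\big\||R|\big\|_*\le2\varepsilon D+(C/\varepsilon)(B+\eta D).\tag{5}$$

We turn to the linear term. Choose a polynomial $P(t)=\sum_nc_nt^n$, depending only on $\varepsilon$, with $|t|\le P(t)\le|t|+\varepsilon$ on $[-1,1]$. Ignore wires with $h_j=0$, and put
$$P_j=|h_j|\,P\big(\partial_jF(\mathbf x)/|h_j|\big).$$
Then $|\partial_jF(\mathbf x)|\le P_j\le|\partial_jF(\mathbf x)|+\varepsilon|h_j|$. Since $\mathbf x$ is a function of $X$,
$$\overline{|\nabla F(\mathbf x)\cdot\mathbf u|}\le\sum_jP_j\,\overline{|u_j|}=\sum_jP_j\,\overline{|e_j|}+\sum_jP_jN_j.\tag{6}$$

By Lemma 7, the first sum on the right is at most
$$\Big(\sum_jw_j\big(\overline{|e_j|}\big)^2\Big)^{1/2}+\varepsilon\sum_j|h_j|\,\overline{|e_j|}.$$
Its $L^2$ norm is therefore at most $(\lambda_1+C\varepsilon)A$.

In the second sum, $P_j$ may depend on nodes later than the tail of $j$. We remove this dependence by passing to tensor powers:
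$$\sum_jP_jN_j=\sum_nc_n\Big\langle\phi(\mathbf x)^{\otimes n},\ \sum_j|h_j|^{1-n}h_j^{\otimes n}N_j\Big\rangle .$$
We have $|\phi(\mathbf x)^{\otimes n}|\le1$, and the deterministic vector multiplying $N_j$ has norm $|h_j|$. Group the wires by tail and use the orthogonality of the $N_s$. The $L^2$ norm of this sum is then at most
$$\sum_n|c_n|\Big(r\sum_j|h_j|^2\Big)^{1/2}D\le C_\varepsilon\sqrt\eta\,D.$$

Combining these bounds with (5), (6) and $A\le D$ yields
$$A_v\le\lambda_1A+C\varepsilon D+C_\varepsilon\big(B+\sqrt\eta\,D\big).\tag{7}$$

**Step 3: the bound on $D_v$.** If $p=0$, the gate is constant and $D_v=0$. Otherwise, by Lemma 6, given $\mathcal G_{v-1}$ each value of $X_v$ has probability at least $q=p^{4/3}/C$.

Given $\mathcal G_{v-1}$, the variable $\overline{|u_v|}$ is a nonnegative function of $X_v$ with mean $\overline{|e_v|}$. It is therefore at most $\overline{|e_v|}/q$, and its conditional second moment is at most $(\overline{|e_v|})^2/q$. Thus
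$$D_v\le Cp^{-2/3}A_v .$$

Also $|e_v|\le\sum_j|h_j||u_j|$. This gives $A_v\le Cp^{3/4}D$, and so $D_v\le Cp^{1/12}D$.

Use the second bound on $D_v$ when $Cp^{1/12}\le\theta$, and the first otherwise. For a constant $L=L(\theta)\ge1$ we obtain
$$D_v\le\max\{\theta D,\ LA_v\}.\tag{8}$$

### 3.3 The induction

Choose $\varepsilon$, then $\beta\in(0,1)$, then $\gamma$, small enough that the constants in (7) and (4) satisfy
$$\lambda_1+C\varepsilon L+C_\varepsilon(\beta+\sqrt\gamma\,L)\le\theta,\qquad\lambda_1\beta+C\gamma L\le\theta\beta .$$
Let $T_v=(4/\beta)\theta^{d(v)}$. We claim that for every node,
$$A_v\le T_v,\qquad B_v\le\beta T_v,\qquad D_v\le LT_v .$$

If $d(v)=\infty$, all three quantities vanish. If $d(v)=0$, they equal $2$, $4$ and $2$, and the claim holds.

Otherwise $v$ is a gate, and each parent $s$ has $d(s)\ge d(v)-1$. By induction in topological order,
$$A\le T_v/\theta,\qquad B\le\beta T_v/\theta,\qquad D\le LT_v/\theta.$$
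Now (7), (4) and (8) give the three claimed bounds in turn.

Finally,
$$\mathbb P(X_v\ne X_v')=\tfrac12\mathbb E|u_v|\le\tfrac12D_v\le(2L/\beta)\,\theta^{d(v)}.\qquad∎$$

## 4. Thresholds and optimal reliability

### 4.1 Achievability

We recall the classical argument of [1, 2, 3], which works under both wire and gate noise. Take $k\ge3$ odd; for even $k$, use $k-1$ wires.

The majority of $k$ independent bits of mean $m$, each read through noise, has mean $G_k(m)$. The function $G_k$ is odd, and
$$G_k'(m)=\rho\kappa_k(1-\rho^2m^2)^{(k-1)/2}.$$
Suppose $\rho\kappa_k>1$. By strict concavity on $[0,1]$, $G_k$ has a unique positive fixed point $a_k$, and it attracts all of $(0,1]$. So any function that a formula computes with positive advantage can be amplified. Iterated majority of independent copies brings the output mean arbitrarily close to $a_k\varphi(x)$.

Literals and constants have positive advantage, and negation preserves it. Now apply a three-input majority to amplified formulas for $\varphi_1,\varphi_2,\varphi_3$. With $b=\rho a_k<1$, the output mean approaches
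$$\tfrac12\big(b(\varphi_1+\varphi_2+\varphi_3)-b^3\varphi_1\varphi_2\varphi_3\big).$$
This has the sign of $\mathrm{Maj}(\varphi_1,\varphi_2,\varphi_3)$. These operations generate all Boolean functions, so
$$\mathrm{Adv}(k,\rho,1)\ge a_k>0.\tag{9}$$
Formulas are layered and have congestion at most $1$.

### 4.2 Proof of Corollary 2

For $k\ge2$, fewer than $k^\ell$ nodes lie at distance less than $\ell$ from the output. So in any circuit for parity on $k^\ell$ variables, some input is at distance at least $\ell$. Flipping that input changes the parity.

Fix $\varepsilon>0$ and suppose $k\rho^2\le\pi/2-\varepsilon$ with $k$ large. Theorem 1 bounds the advantage by $C\theta^\ell$. Since $\ell$ is arbitrary, $\mathrm{Adv}=0$. The matching lower bound is (9). ∎

### 4.3 Proof of Corollary 3

Suppose the gates of layers $m+1,\dots,n$ have multiplicity at most $\gamma k$. Condition on layer $m$ in both executions and treat it as the input. Theorem 1 and a union bound give
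$$\Delta_n\le CL_n\theta^{n-m}.\tag{10}$$
Taking $m=0$ proves (a).

For (b), take $k$ with $\gamma k\ge3$, and $m=n-\lceil\log n\rceil$. These layers contain $O(\log^2n)$ gates. Each has four wires from one parent with probability $O_k(\log^{-3}n)$. So with probability tending to one, (10) holds simultaneously for all choices of gates. Almost surely it then holds for infinitely many $n$. Its right side tends to zero and $\Delta_n$ is nonincreasing, which proves (b).

For (c), apply Theorem 1 to the backward cone of a finite set $S$ of sites at time $t$. For any two initial states, the laws on $S$ are within $C|S|\theta^t$ in total variation. An invariant measure exists by compactness. This bound gives its uniqueness and exponential convergence to it. ∎

### 4.4 Proof of Theorem 4

Put $G(t)=\operatorname{erf}(ct/\sqrt2)$. By the central limit theorem, $G_k\to G$. If $0<m<a_*(c)$, then $G(m)>m$. So for large $k$ we have $G_k(m)>m$, and hence $a_k>m$. With (9), this gives the lower bound.

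For the upper bound we iterate a concave contraction curve, as in [10]. First, uniformly over gates and over $y,y'\in[-1,1]^d$,
$$\tfrac12|F(y)-F(y')|\le G\Big(\frac{|y-y'|}{2\sqrt k}\Big)+o(1).\tag{11}$$

To see this, bound the left side by the total variation distance between the product laws with means $\rho y$ and $\rho y'$. Put $s=\rho|y-y'|$. The log-likelihood ratio is a sum of independent terms of size $O(\rho)$. Under the two laws it has mean $\pm s^2/2+o(1)$ and variance $s^2+o(1)$. Along any subsequence with $s\to s_0$, the distance therefore tends to $\operatorname{erf}(s_0/(2\sqrt2))$. This follows from Lindeberg's theorem if $s_0>0$ and from Pinsker's inequality if $s_0=0$. That proves (11).

Second, $t\mapsto G(\sqrt t)^2$ is concave. Indeed, the derivative of $\operatorname{erf}(\sqrt t)^2$ is proportional to $e^{-t}\operatorname{erf}(\sqrt t)/\sqrt t$, which is decreasing.

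**Wire noise.** Use the notation of Section 3, and let $\alpha_v=\frac12\|\mu_v'-\mu_v\|_2\le1$. At a gate $v$, let $\mathbf m$ be the vector of the values $\mu_s$ at the tails of its wires, and define $\mathbf m'$ likewise. The variables $X_s-\mu_s$ are orthogonal with variance at most one. So by (1),
$$\mathbb E|F(\mathbf x)-F(\mathbf m)|^2\le\mathbb E|H(\mathbf x-\mathbf m)|^2\le r\sum_j|h_j|^2=o(1).\tag{12}$$
The same holds for the second execution.

Let $\alpha$ be the largest $\alpha_s$ among the parents. Then $\mathbb E|\mathbf m-\mathbf m'|^2\le4k\alpha^2$. Now (11), (12) and Jensen's inequality give, uniformly over all circuits,
$$\alpha_v\le G(\alpha)+o(1).\tag{13}$$

For fixed $\ell$, every node with $d(v)>\ell$ therefore has $\alpha_v\le G^{\circ\ell}(1)+o(1)$. Take parity and flip a distant input, as in Section 4.2. The advantage is at most $\frac12|\mathbb EX_v-\mathbb EX'_v|\le\alpha_v$, where $v$ is the output. Hence $\limsup\mathrm{Adv}\le G^{\circ\ell}(1)$. As $\ell\to\infty$, this decreases to $a_*(c)$.

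**Gate noise.** Let $X_v$ be the value of $v$ before its flip. Let $\mu_v$ be its conditional mean given these values on the preceding layer. Run the two executions independently.

Suppose $v$ lies in layer $t$ and $d(v)\ge2$. Absorb the inputs that $v$ reads, which agree in both executions, into its function. Then $\mu_v=F(\mathbf x)$, where $\mathbf x$ lists the values of its distinct parent gates.

Condition on the values of layer $t-2$ before their flips. Each $x_j$ then has mean $m_j$. It is a function of its own random seed and of the flips of the gates it reads. These sources of randomness are independent, and each affects at most $r$ of the $x_j$.

In the orthogonal (Hoeffding) decomposition $x_j-m_j=\sum_{S\ne\emptyset}x_{j,S}$, each $S$ thus occurs for at most $r$ indices $j$. By orthogonality and Cauchy–Schwarz,
$$\mathbb E|H(\mathbf x-\mathbf m)|^2=\sum_{S\ne\emptyset}\mathbb E\Big|\sum_jh_jx_{j,S}\Big|^2\le r\sum_j|h_j|^2.$$
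So (12) and (13) hold whenever $d(v)\ge2$, and the argument concludes as before. ∎

## 5. Proof of Theorem 5

**(a)** We use a form of von Neumann's multiplexing in which many gates deliberately read the same wires.

Let $g=\lfloor k/6\rfloor$, so that $g\rho^2\ge8$. A *bundle* is a set of $g$ identical gates with identical parents. Write the target function as a NAND formula and build bundles recursively:

- The bundle for a variable copies that variable.
- For $\mathrm{NAND}(\varphi_1,\varphi_2)$, build three disjoint pairs of bundles for $(\varphi_1,\varphi_2)$. Each gate of the new bundle reads all $6g$ outputs and decodes each of the six bundles by majority. It applies NAND to each pair and takes the majority of the three results.

Realize the noise with independent uniform variables $V_v\in[0,1]$, so that gate $v$ can flip only if $V_v<\delta$. Call a bundle *faulty* if $V_v<\delta$ for at least half of its gates. By Hoeffding's inequality, this has probability at most $e^{-g\rho^2/2}\le e^{-4}<1/48$.

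Call a bundle *bad* if it is faulty, or if at least two of its three pairs contain a bad bundle. The three pairs are independent. By induction,
$$\mathbb P(\text{bad})\le\frac1{48}+3\Big(\frac2{24}\Big)^2=\frac1{24}.$$
Also by induction, a bundle that is not bad has a strict majority of correct outputs. The output gate takes the majority of the top bundle.

**(b)** Some variable on which the function depends is at distance at least $3$ from the output. Choose two inputs that differ only in this variable and have different function values. Let every gate at distance at least $2$ from the output flip independently with probability exactly $\delta$.

Let $s$ be a gate feeding the output. Let $q\ge q'$ be the probabilities, under the two inputs, that $s$ computes $+1$ before its own flip.

Apart from variables that agree, $s$ sees at most $k$ bits, each through a fresh binary symmetric channel. The total variation distance between two such views is largest when the two transmitted words are antipodal. Hence
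$$q-q'\le1-\mathbb P\big(\mathrm{Bin}(k,\delta)\ge k/2\big).$$
By the usual Berry–Esseen theorem and the Gaussian tail estimate, this binomial probability is at least $k^{-(1-\varepsilon)/2-o(1)}$. For large $k$ it exceeds $2\rho$. So
$$q-q'\le1-2\rho\le\frac{1-\rho}{1+\rho}=\frac\delta{1-\delta}.$$

Consequently $\delta'=(q-q')/(1+q-q')$ is at most $\delta$. On the input corresponding to $q$, flip $s$ with probability $\delta'$ when it computes $+1$, and never otherwise. On the other input, do the same when it computes $-1$. Since
$$(1-\delta')q=q'+\delta'(1-q'),$$
the gate $s$ now has the same output law on both inputs.

Do this for every gate feeding the output. In a formula these gates are independent, so the output has the same law on both inputs. The advantage cannot be positive. ∎

## 6. What remains open

The results are asymptotic in $k$. They do not give the exact circuit threshold for any fixed $k$.

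Theorem 1 does not cover gates that take a large constant fraction of their wires from a single node.

Under independent gate noise, Theorem 4 covers only layered circuits of congestion $o(k)$. Below $\pi/2$ it shows that their advantage tends to zero, not that it equals zero. The threshold for unrestricted circuits with independent gate noise remains open. The densely shared wiring left uncovered is the kind that Theorem 5 shows to be useful against state-dependent noise.
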